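\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\sn}{\mathbb S^n}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\id}{id}

\begin{document}

\title{The growth of the Rickman--Picard constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for $n\ge3$ the largest number of values omitted by a non-constant $K$-quasiregular map $\R^n\to\sn$ is $K^{n-1+o(1)}$ as $K\to\infty$.
\end{abstract}

\maketitle

\section{Introduction}

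By Picard's theorem, a non-constant meromorphic function in the plane omits at most two values. Rickman \cite{Ri1} proved that the number of values omitted by a quasiregular map of $\R^n$ is bounded in terms of the dimension and the distortion. In this paper we find the exponent with which this number grows as the distortion increases.

We first fix the terminology. A continuous map $f\colon\R^n\to\sn$ of class $W^{1,n}_{loc}$ is \emph{$K$-quasiregular} if
\[
\|Df\|^n\le KJ_f\quad\text{almost everywhere},
\]
where $J_f$ is the Jacobian. All our quasiregular maps are non-constant. The least such $K$ is the outer dilatation $K_O(f)$. The inner dilatation $K_I(f)$ is the least $K'$ with $J_f\le K'\min_{|\xi|=1}|Df\,\xi|^n$ almost everywhere; it satisfies $K_I\le K_O^{n-1}$. Let $q_0(n,K)$ be the largest number of points of $\sn$ omitted by a $K$-quasiregular map.

\begin{theorem}\label{main}
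Let $n\ge3$ and $\eps>0$. There are positive constants $c(n,\eps)$ and $C(n)$ such that for all $K\ge1$,
\[
c(n,\eps)\,K^{n-1-\eps}\le q_0(n,K)\le C(n)\,K^{n-1}.
\]
\end{theorem}

The upper bound is a consequence of the following estimate.

\begin{theorem}\label{upper}
For $n\ge2$, a quasiregular map $f\colon\R^n\to\sn$ omits at most $C(n)\,(K_O(f)K_I(f))^{(n-1)/n}$ points.
\end{theorem}

Potential-theoretic proofs that $q_0(n,K)<\infty$ were given by Eremenko and Lewis \cite{EL}, Lewis \cite{Le}, and Bonk and Poggi-Corradini \cite{BP}. The theorem has been extended to other targets \cite{HR} and to quasiregular values \cite{KO,KZ}. These results leave the dependence on $K$ unspecified, although following the constants through \cite{BP} gives a polynomial bound with a larger exponent than ours. In the other direction, $q_0(2,K)=2$, while $q_0(n,K)\to\infty$ as $K\to\infty$ by constructions of Rickman \cite{Ri2} for $n=3$ and of Drasin and Pankka \cite{DP} for all $n\ge3$. We know of no earlier explicit rate for this divergence.

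The proof of Theorem~\ref{upper} refines the argument of \cite{BP}. The lower bound uses only elementary piecewise linear topology \cite{RS}, and so it also gives an independent proof that $q_0(n,K)$ is unbounded. Two of its ideas come from \cite{Ri2,DP}: the use of domains that resemble the Lakes of Wada (see also \cite{PW2}), and the addition of sheets to a branched cover. Proposition~\ref{ext} is a uniform relative of an extension theorem of Pankka and Wu \cite[Theorem~1.8]{PW1}; for $n=3$ compare also \cite{BE}.

We do not remove the $\eps$ from Theorem~\ref{main}, and so we leave open whether $q_0(n,K)$ is comparable to $K^{n-1}$. Note also that our $K$ bounds the outer dilatation, as in \cite{BP}. In terms of $\max\{K_O,K_I\}$, Theorem~\ref{upper} gives the exponent $2-2/n$, which we do not claim to be optimal.

\section{Synopsis}

If $f$ omits $q$ points, then small neighborhoods of these points have disjoint unbounded preimages. In a unit ball crossed by all of them, one has width at most about $q^{-1/(n-1)}$. On the other hand, compressing a tube of length $1$ and width $1/K$ to a cube costs distortion $K$. This suggests the relation $q\approx K^{n-1}$.

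Section~\ref{s:upper} turns this into an upper bound. The new point is that the thinness of one preimage is used twice. It makes a capacity large, as in \cite{BP}, and it also makes the energy of a cut-off function small.

For the lower bound we regard a sphere with $q$ punctures as a union of pieces $N_v$, indexed by the vertices of a tree with $q$ ends and joined by cylinders. We cut $\R^n$ into corresponding regions $W_v$, called slabs. The construction has three ingredients.

In Section~\ref{s:ext} we show that a map on $\partial W_v$ extends, after the addition of sheets, to a map $W_v\to N_v$ of bounded distortion. The hypothesis is that the sheets over the different boundary spheres of $N_v$ can be matched at bounded distance.

This hypothesis will not hold at first, so sheets have to be moved. In Section~\ref{s:finger} we construct a finger of length $L$ and width $1$ that distributes $L$ sheets along its length and has distortion $O(L)$.

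In Section~\ref{s:wada} we arrange the slabs so that fingers of length $L=q^{1/(n-1)+o(1)}$ suffice. The pieces are put together in Section~\ref{s:proof}.

We write $X\lesssim Y$ if $X\le CY$. In Sections~\ref{s:upper} and~\ref{s:finger} the constant $C$ depends only on $n$.

\section{The upper bound}\label{s:upper}

Suppose that $f$ omits $q+1$ points of $\sn=\R^n\cup\{\infty\}$. We may assume that one of them is $\infty$ and that $q$ is large in terms of $n$. Let $\mu$ be the pull-back of spherical measure by $f$, and put
\[
G=J_f^{2/n}(Df)^{-1}((Df)^{-1})^t,\qquad |\xi|_G^2=G\xi\cdot\xi,\qquad \cA(\xi)=|\xi|_G^{n-2}G\xi .
\]
Then $K_O^{-1}|\xi|^n\le|\xi|_G^n\le K_I|\xi|^n$. We take three facts from \cite{BP}, numbered as in the arXiv version.

\begin{itemize}
\item[(F1)] There are continuous functions $u_1,\dots,u_q\ge0$ in $W^{1,n}_{loc}(\R^n)$ with
\[
-\int\cA(\nabla u_k)\cdot\nabla\psi=\int\psi\,d\mu
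\]
for all continuous $\psi\in W^{1,n}(\R^n)$ of compact support. No set $\{u_k>t\}$ has a bounded component, and for some $t_0>0$ the sets $\Omega_k=\{u_k\ge t_0\}$ are disjoint (Lemmas~4.4 and~5.1, and the discussion before the latter).
\item[(F2)] There are balls $B$ with $\mu(B)$ arbitrarily large and $\mu(8B)\lesssim\mu(B)$ (Lemma~2.1 and the discussion after Lemma~5.4).
\item[(F3)] Suppose that a continuous $W^{1,n}$ function $u$ on a round $(n-1)$-sphere takes the values $M/3$ and $2M/3$, where $M>0$. Then the set $V=\{M/3<u<2M/3\}$ satisfies $\int_V|\nabla u|^n\gtrsim M^n\operatorname{area}(V)^{-1/(n-1)}$ (proof of Lemma~5.3).
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{upper}]
Take a ball $B$ of radius $r$ as in (F2), with $a=\mu(B)$ very large. Choose $k$ with $|\Omega_k\cap8B|\le|8B|/q$, and put
\[
u=u_k,\qquad M=\sup_{2B}u,\qquad\gamma=K_I/q.
\]
Let $\varphi$ be a smooth function supported in $8B$, with $0\le\varphi\le1$ and $|\nabla\varphi|\lesssim1/r$. Then $\int|\nabla\varphi|_G^n\lesssim K_I$ and $\int_{\Omega_k}|\nabla\varphi|_G^n\lesssim\gamma$. For $t>0$ set
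\[
E(t)=\int_{\{u<t\}}\varphi^n|\nabla u|_G^n,\qquad
I(t)=\int_{\{u<t\}}\varphi^{n-1}|\nabla u|_G^{n-1}|\nabla\varphi|_G .
\]
The test function $(t-u)_+\varphi^n$ gives
\begin{equation}\label{e:test}
E(t)\lesssim t\,(a+I(t)).
\end{equation}
By H\"older's inequality, $I(t_0)\lesssim E(t_0)^{(n-1)/n}K_I^{1/n}$. Hence $E(t_0)\lesssim t_0a+t_0^nK_I$, and so $I(t_0)\le a/(2n)$ once $a$ is large. Applying H\"older's inequality on $\Omega_k$, we get
\begin{equation}\label{e:I}
I(t)\le\frac a{2n}+CE(t)^{(n-1)/n}\gamma^{1/n}
\end{equation}
for all $t$. Together with \eqref{e:test} this yields
\begin{equation}\label{e:E}
E(t)\lesssim ta+t^n\gamma .
\end{equation}

First let $\varphi=1$ on $B$, with support in $2B$. The test function $\varphi^n$ shows that $M>0$ and $a\le nI(2M)$. By \eqref{e:I} and \eqref{e:E},
\[
a^n\lesssim M^{n-1}\gamma\,(a+M^{n-1}\gamma)^{n-1}.
\]
Therefore $a\lesssim M^{n-1}\gamma$. In particular, $M>3t_0$ if $a$ is large.

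Now let $\varphi=1$ on $4B$. Then \eqref{e:E} gives
\begin{equation}\label{e:up}
\int_{4B\cap\{u<M\}}|\nabla u|^n\le K_OE(M)\lesssim M^nK_OK_I/q .
\end{equation}
Consider the spheres concentric with $B$ whose radii lie in $(2r,4r)$. By (F1), each meets $\{u>2M/3\}$. For at least half of the radii, the sphere meets $\Omega_k$ in area $\lesssim r^{n-1}/q$. As $q$ is large, such a sphere also meets $\{u<M/3\}$. Integrating (F3) over these radii, we see that the left side of \eqref{e:up} is $\gtrsim M^nq^{1/(n-1)}$. Thus $q^{n/(n-1)}\lesssim K_OK_I$.
\end{proof}

\section{Extension of branched covers}\label{s:ext}

From now on $n\ge3$ and $d=n-1$. Manifolds are oriented and piecewise linear (PL), and balls, disks and arcs are PL and locally flat. Our model $d$-sphere $S$ is the double of the cube $[0,1]^d$, that is, two copies of it glued along the boundary.

A PL map between manifolds of the same dimension is \emph{positive} if it is an orientation-preserving embedding on each top-dimensional simplex of some triangulation. Such a map is locally injective outside a set of codimension two, its branch set.

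\subsection*{Uniformity}
A triangulated manifold carries the path metric in which all simplices are regular with unit edges. Consider a collection of such manifolds, with PL maps into finitely many fixed compact manifolds. We call it \emph{uniform} if the vertex degrees are bounded and the restrictions of the maps to simplices come from a finite list. We freely pass to subdivisions chosen, simplex by simplex, from a finite list. For uniform positive maps, $\|Df\|$ is bounded above and $J_f$ is bounded away from zero.

We will use the following \emph{locality principle}. Suppose that a family of PL modifications is to be made to uniform data. Assume that each is confined to a set of bounded diameter, that each simplex meets boundedly many of these sets, and that each modification remains possible after others have been made. Then the result can be taken uniform. Indeed, we can divide the modifications into boundedly many rounds, so that those in one round are far apart. In each round only finitely many local configurations occur up to isomorphism, and we fix one modification for each. In particular, collars can be chosen uniformly.

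\subsection*{Adding sheets}
Let $\beta\colon\Sigma\to S$ be positive. A \emph{dock} is a ball $\Delta\subset\Sigma$ such that $\beta$ is injective on a neighborhood of $\Delta$. Take a disk $\sigma\subset\inte\Delta$ of codimension one. Slit $\Sigma$ along $\sigma$, slit a copy of $S$ along $\beta(\sigma)$, and glue the two crosswise. This replaces $\Delta$ by the connected sum $\Delta\#S$, which we identify with $\Delta$ by any PL homeomorphism fixing the boundary. We say that the resulting positive map $\Sigma\to S$ arises by \emph{adding a sheet} at $\Delta$. Near the rim $\partial\sigma$ it is the standard two-fold branched cover. The same operation applies to maps into $\sn$.

Let $B_1,\dots,B_r\subset\sn$ be disjoint closed balls, let $N=\sn\setminus\bigcup_e\inte B_e$, and identify each $\partial B_e$ with $S$. Let $W$ be an $n$-manifold whose boundary is the disjoint union of closed sets $\Sigma_1,\dots,\Sigma_r$. They need not be compact or connected. Boundary maps are called positive with respect to the boundary orientations of $W$ and $N$.

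Given a positive map $f\colon W\to\sn$, a \emph{cap} over $B_e$ is a ball in $\inte W$ that is mapped onto $B_e$ and has a neighborhood on which $f$ is injective. We call $f$ \emph{admissible} if, for each $e$, it restricts to a positive map $\Sigma_e\to\partial B_e$ and $f^{-1}(B_e)$ is the union of $\Sigma_e$ and a locally finite family of disjoint caps. If there are no caps, then $f(W)\subset N$. An admissible map has local degree one at the points of a dock in $\partial W$, and so it is injective near that dock.

\begin{lemma}[Removing a cap]\label{dock}
Let $f$ be admissible, and let $G\subset W$ be a connected open set that contains every cap it meets. Suppose that $G$ contains a dock $\Delta_e\subset\Sigma_e$ for each $e$.
\begin{itemize}
\item[(a)] By changing $f$ on a compact subset of $G$, we can add a sheet at each $\Delta_e$, in any prescribed way.
\item[(b)] If $G$ also contains a cap over some $B_e$ and a dock $\Delta'\subset\Sigma_e$ disjoint from $\Delta_e$, then we can at the same time add a prescribed sheet at $\Delta'$ and remove this cap.
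\end{itemize}
The new map is admissible, and its other caps and boundary values are those of $f$.
\end{lemma}

\begin{proof}
We first describe a basic move. Let $x$ be a point near which $f$ is the standard two-fold branched cover. Let $\gamma$ be an arc from $f(x)$ through $\inte N$ to $\partial B_e$, with two lifts from $x$ that otherwise avoid the branch set. Suppose that one lift ends in the interior of a dock $\Delta$ and the other on a cap. We claim that the cap can be traded for a sheet at $\Delta$, by a change in any neighborhood of the lifts, the dock and the cap.

Let $\sigma\subset\Delta$ be the prescribed slit, and identify $\Delta$ with $f(\Delta)$. Take a thin collar $S\times[0,1]$ of $\partial B_e$ in $N$. Let $V$ be the ball formed by $\Delta\times[0,1]$ and a thin neighborhood of $\gamma$. Near the lifts, $f$ is a double cover of $V$, branched over a small unknotted $(n-2)$-disk through $f(x)$. We may therefore write $V=\Delta\times[0,2]$ so that this cover consists of two copies of $V$, glued crosswise along $\sigma\times[3/2,2]$. The first copy meets $\partial W$ in $\Delta$. Enlarge the second by the cap and the adjacent copy of $S\times[0,1]$. The union $P$ is a boundary connected sum of two balls, and hence a ball.

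Now delete the interior of the cap and lengthen the slit to $\sigma\times[0,2]$. The result is
\[
P'=\bigl((\Delta\#S)\times[0,1]\bigr)\cup\bigl((\Delta\#\Delta)\times[1,2]\bigr),
\]
with its natural positive map to $N$. It is a ball with a collar attached to a part of its boundary, so it is again a ball. Its boundary and boundary map agree with those of $P$, except that $\Delta$ has become $\Delta\#S$. The prescribed identification $\partial P\to\partial P'$ extends to the balls, and the claim follows.

To prove (a), take a small $(n-1)$-disk $\tau\subset G$ over $\inte N$, whose image misses the branch values. Join distinct points of its rim to the docks $\Delta_e$ by arcs in $G$ that otherwise avoid the caps, the branch set and $f^{-1}(f(\tau))$. This is possible because disjoint balls, sets of codimension two and small disjoint disks do not separate. Since $n\ge3$, general position makes the images of these arcs embedded and disjoint.

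Add a sheet $\sn$ to $f$ along $\tau$. This creates one new cap over each $B_e$. The image of the arc leading to $\Delta_e$ has a second lift, which runs in the new sheet and ends on the new cap over $B_e$. Apply the basic move for each $e$.

For (b), choose $x_1$ on the boundary of the given cap and $x_2\in\inte\Delta'$ with $f(x_1)=f(x_2)$. A small neighborhood of this value in $N$ has disjoint homeomorphic lifts $U_1\ni x_1$ and $U_2\ni x_2$. Proceed as in (a), with $\tau\subset U_1$ and with one more arc. This arc runs from the rim of $\tau$ to $U_2$ under the same restrictions as before. It then stays in $U_2$, crosses the copy of $\tau$ there once, and ends at $x_2$. The second lift of its image runs in the new sheet up to the crossing. There it passes into $U_1$, and it ends at $x_1$. One more basic move removes the given cap.
\end{proof}

Repeated use of (a), starting from a product map, gives the following.

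\begin{corollary}\label{conc}
Suppose that two maps $S\to S$ arise from one positive map by adding the same number of sheets in succession. Then they are the boundary values of a positive map $S\times[0,1]\to S\times[0,1]$.
\end{corollary}

For families $X,X'$ of points of $W$, repetitions allowed, we write $X\sim X'$ if there is a bijection between them that moves points a bounded distance. We write $sX$ for the union of $s$ copies of $X$.

\begin{proposition}[Extension]\label{ext}
Let $W$ and positive maps $\beta_e\colon\Sigma_e\to S$ be uniform. Let $y\in S$ be generic, and put $Z_e=\beta_e^{-1}(y)$. Suppose that $Z_e\sim Z_1$ for all $e$, and that every point of $W$ is at bounded distance from $Z_1$.

Let $\alpha\colon S\to S$ arise from the identity by adding $s$ sheets at disjoint docks close to $y$. If $s$ is large enough, then the maps $\alpha\circ\beta_e$ extend to a uniform positive map $W\to N$.
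\end{proposition}

Since $W$ may be disconnected, one $\alpha$ serves for a whole uniform collection with common distance bounds.

\begin{proof}
We begin with an admissible extension of the $\beta_e$, using a device that goes back to Alexander \cite{Al}. Choose a PL chart $\R^n\subset\sn$ containing all $B_e$. Subdivide $W$ so that $\partial W$ is a full subcomplex and the $\beta_e$ are linear on simplices. Color the interior vertices with boundedly many colors, adjacent vertices differently, and send the colors to generic points of $\R^n$. The linear extension is non-degenerate on each $n$-simplex. Where it reverses orientation, replace it by a PL homeomorphism onto the complementary ball in $\sn$ with the same boundary values. This gives a uniform positive map.

The image of the $(n-1)$-skeleton is a finite union of simplices, so it misses a small ball $B_e'\subset\inte B_e$. Attach an outer collar to $\Sigma_e$, and map it by $\beta_e\times\id$ to the shell $B_e\setminus\inte B_e'$. Now identify the enlarged manifold with $W$, and move each $B_e'$ back onto $B_e$. We obtain a uniform admissible extension $f$.

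Let $C_e$ be the family of caps over $B_e$, each represented by one of its points, and let $C=\bigsqcup_e C_e$. Join the copies of $y$ on the spheres $\partial B_e$ by a tree in $N$ that avoids the branch values. By uniformity, its preimage is a family $Y$ of disjoint copies of the tree, of bounded diameter. Each copy has one end over each $\partial B_e$, lying in $Z_e$ or on a cap. Hence $Y\sim Z_e\sqcup C_e$ for all $e$.

The family $Y\sqcup C$ has boundedly many members in each simplex. For large $s$ it therefore injects into $sZ_1$ with bounded displacement, say $sZ_1\sim Y\sqcup C\sqcup X$. Consequently
\[
sZ_e\sim C_e\sqcup C\sqcup(Z_1\sqcup X)\qquad\text{for each }e.
\]
The map $\alpha\circ\beta_e$ arises from $\beta_e$ by adding sheets at disjoint docks indexed by $sZ_e$. The displayed relation allots to each cap one nearby dock on every $\Sigma_e$, and a second one for its own index $e$. It also groups the remaining docks into $r$-tuples of bounded diameter, with one dock on each $\Sigma_e$. Apply Lemma~\ref{dock}(b) to the caps and Lemma~\ref{dock}(a) to these tuples. No caps remain, and by the locality principle the result is uniform.
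\end{proof}

\section{Fingers}\label{s:finger}

Let $\Pi\colon\R^d\to S$ be the folding map. It is the identity from $[0,1]^d$ to the first cube of $S$, and reflection in a hyperplane $\{x_l=j\}$, $j\in\Z$, corresponds to exchanging the two cubes. Let $S_L$ be the double of $[0,L]\times[0,1]^{d-1}$, where $L$ is a positive integer. A map of this box into $\R^d$ that sends faces into such hyperplanes induces, after folding, a map $S_L\to S$.

In particular, the identity induces a map $\Pi\colon S_L\to S$ of degree $L$. Doubling $x_l$ induces a map $E_l\colon S\to S$ of degree two. Products of such maps give the Latt\`es-type maps of \cite{Ma}. Let $O_c$ be the ball $\{|x|_\infty<c\}$ about the corner $0$ of $S$ or $S_L$.

\begin{lemma}\label{hom}
There are $c\in(0,1/8)$ and Lipschitz homotopies $H^l_t$, $0\le t\le1$, from $E_l$ to $E_1$ with the following properties. Each $H_t^l$ has Jacobian $\gtrsim1$, and on $O_c$ it is a diagonal linear map with entries in $[1,2]$.
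\end{lemma}

\begin{proof}
Let $\widetilde E_l$ be induced by $x_l\mapsto\max\{x_l,3x_l-1\}$. Linear interpolation joins $E_l$ to $\widetilde E_l$, and $\widetilde E_l$ is the identity on $O_{1/2}$. For $l\ne1$, let $\rho$ be the isometry of $S$ that exchanges $x_1$ with $x_l$ and also exchanges the two cubes. It preserves orientation, fixes $0$, and conjugates $\widetilde E_1$ to $\widetilde E_l$. Take a PL isotopy $\rho_t$ from $\rho$ to the identity that fixes $0$. The maps $\rho_t\widetilde E_1\rho_t^{-1}$ join $\widetilde E_l$ to $\widetilde E_1$, and they equal the identity on a fixed neighborhood of $0$.
\end{proof}

Put $O=O_{c/10}$, $D=S\setminus O$ and $D_L=S_L\setminus O$. In the block $Y_1=D\times[0,1]$, the spheres $\{x_1=s\}\times\{1\}$ with $1/4\le s\le3/4$ span parallel $d$-disks. We choose these so that they sweep out a solid cylinder
\[
[1/4,3/4]\times B^d\subset\{x_1>1/8\}\times(0,1].
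\]
Let $Y_L$ be obtained by stretching this cylinder to length $L-1/2$. Thus $Y_L$ is a block with a long finger attached, and its top is a copy of $D_L$. Attach a collar to the top, and put
\[
X_L=Y_L\cup(D_L\times[1,2]).
\]
The boundary of $X_L$ consists of the bottom $D\times\{0\}$, the side $\partial D\times[0,2]$ and the top $D_L\times\{2\}$.

\begin{lemma}[Distortion of a finger]\label{finger}
Let $L=2^\ell\ge2$ and $m=L^{1/d}$. There is a Lipschitz map $w\colon X_L\to S\times[0,2m]$ with
\[
\|Dw\|\lesssim m,\qquad J_w\gtrsim m,
\]
and hence $\|Dw\|^n\lesssim LJ_w$. It sends the bottom into $S\times\{0\}$, equals $(x,t)\mapsto(x,mt)$ on the side, and equals $(\Pi,2m)$ on the top.
\end{lemma}

\begin{proof}
For $0\le z\le\ell$, let $\lambda_z\colon[0,L]\to[0,1]$ be the increasing homeomorphism that has slope $2^{-z}$ on the two end intervals of length $1/4$ and is linear between them. All its slopes lie in $[1/(2L),2^{-z}]$. Applying it to $x_1$, we regard it as a map $S_L\to S$.

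Let $P_\ell=\id$ and $P_i=P_{i+1}E_{l(i)}$, where $l(i)$ runs cyclically through $1,\dots,d$. Then $P_i$ has Jacobian $2^{-i}L$ and Lipschitz constant $\lesssim2^{-i/d}m$. Define
\[
g_z=P_{i+1}\circ H^{l(i)}_{z-i}\circ E_1^i\circ\lambda_z,\qquad i\le z\le i+1,\quad 0\le i<\ell.
\]
This is a homotopy from $g_0=P_0\lambda_0$ to $g_\ell=\Pi$. For $z\in[i,i+1]$, the map $E_1^i\lambda_z$ has bounded derivatives in $x$ and $z$, and Jacobian $\gtrsim2^i/L$. Hence
\begin{equation}\label{e:g}
\|D_{x,z}\,g_z\|\lesssim2^{-i/d}m,\qquad J_{g_z}\gtrsim1 .
\end{equation}

On $O_c$ we have $g_z(x)=\Pi(\Gamma_zx)$, where $\Gamma_z$ is diagonal with entries at least $1/2$. There we replace $g_z$ by
\[
\Pi\bigl((1-\chi)x+\chi\,\Gamma_zx\bigr),\qquad\chi=\chi(|x|_\infty).
\]
Here $\chi(s)=0$ for $s\le c/10$, $\chi(c)=1$, and $0\le s\chi'(s)\le1/2$. The inner map has, after reordering the coordinates, a triangular derivative with diagonal entries at least $1/4$. So the modified maps $\theta_z$ still satisfy \eqref{e:g}, and they are the identity on $\partial O$. Moreover, $\theta_\ell=\Pi$ and $\theta_0=\Theta\circ\lambda_0$. Here $\|D\Theta\|\lesssim m$ and $J_\Theta\gtrsim1$ everywhere, and $J_\Theta=L$ on $\{x_1>1/8\}$.

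Reparametrize $z\in[0,\ell]$ by $t\in[1,2]$, giving $[i,i+1]$ a length proportional to $2^{-i/d}$. On $D_L\times[1,2]$ put $w(x,t)=(\theta_{z(t)}(x),mt)$. The required bounds follow from \eqref{e:g}.

On $Y_L$, let $w$ be the compression $Y_L\to Y_1$ followed by $(x,t)\mapsto(\Theta(x),mt)$. The compression extends $\lambda_0$ and has bounded derivative. Its Jacobian is comparable to $1$, except on the solid cylinder. There it is comparable to $1/L$, and this is compensated by $J_\Theta=L$.
\end{proof}

\section{Cutting up space}\label{s:wada}

Fix integers $\nu\ge2$ and $p\ge1$. In the rest of the paper, bounds may depend on $n$ and $\nu$, but never on $p$.

A \emph{letter} is an element of $(\Z/\nu\Z)^n$ with coordinate sum zero. We consider words of length at most $p$, and call two words \emph{comparable} if one extends the other. Words of length $p$ are \emph{colors}; there are $q=\nu^{dp}$ of them.

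Let $T$ be the following rooted tree with edges of length one. Its vertices are the words and the pairs $(k,j)$, where $k$ is a color, $j\le0$ is an integer, and $(k,0)$ is identified with $k$. The successors of a word $\pi$ that is not a color are the words $\pi i$, with $i$ a letter. The only successor of $(k,j)$ is $(k,j-1)$. The edges of the latter kind form $q$ \emph{rays}. We put $j(v)=j$ for $v=(k,j)$, and $j(v)=0$ if $v$ is a word.

\begin{proposition}\label{wada}
There are integers $b$ and $M$ independent of $p$, nested grids $\cQ_j$ of closed cubes of side $b^{-j}$, non-empty families $\cC_v\subset\cQ_{j(v)-2}$, a triangulation of $\R^n$ by simplices of bounded eccentricity, and a continuous map $u\colon\R^n\to T$ with the following properties.
\begin{itemize}
\item[(a)] Let $v'$ be a successor of $v$. If the edge $vv'$ is not on a ray, then $\cC_{v'}=\cC_v$. Otherwise each cube of $\cC_v$ lies in a cube of $\cC_{v'}$, and each cube of $\cC_{v'}$ contains exactly $M$ cubes of $\cC_v$.
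\item[(b)] The set $U_v=\{x:\dist(u(x),v)<2/3\}$ is covered by $\cC_v$. For $Q\in\cC_v$, the set $R(v,Q)=U_v\cap Q$ is connected, and $u(\inte Q)$ contains the midpoint of each edge from $v$ to a successor.
\item[(c)] The cubes in $\cC_v$ are subcomplexes, and the image of each simplex under $u$ has diameter at most $1/100$. Each $R(v,Q)$ meets $\lesssim\Lambda$ simplices, where
\[
\Lambda=p^n(C_0\nu)^p
\]
and the integer $C_0$ depends only on $n$.
\end{itemize}
\end{proposition}

The proof occupies this section.

\subsection*{Crosses}
Let $b=c_0\nu$, where $c_0=c_0(n)$ is a large multiple of $4$. A cube of $\cQ_j$ has $b^n$ \emph{children} in $\cQ_{j+1}$, indexed by $\{1,\dots,b\}^n$. We place the grids so that the cube containing the origin is always child $(3,\dots,3)$ of its parent. A family of cubes is \emph{face-connected} if any two members are joined by a chain in the family whose consecutive members share a $d$-dimensional piece of boundary.

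At the center of each cube, take a cubical array of $\nu^n$ blocks indexed by $(\Z/\nu\Z)^n$. Each block is a cube of $(4n+4)^n$ children. For a letter $i$, the \emph{hub} $i$ is block $i$ without its two outer layers. For $l=1,\dots,n$, take the row of children in direction $l$ through position $(4l,\dots,4l)$ of block $i$. Its two parts outside the hub are \emph{arms}. The hub and its $2n$ arms form the \emph{cross} $i$. It has at most $C_0\nu$ children, where $C_0=C_0(n)\ge4$.

Different crosses do not touch. Indeed, a line of blocks contains only one letter. Also, since $n\ge3$, two rows in different directions have a common transversal coordinate, and this separates them.

The \emph{window} of a face consists of the children along that face which lie over the central array. The arms end well inside the windows.

\subsection*{Labels}
Suppose that the cubes of $\cQ_j$ are labeled by words, so that touching cubes have comparable labels. Call a cube \emph{solid} if its label is a color, and \emph{blank} if its label is empty. The children of a solid cube inherit its color. A child of a non-solid cube $Q$ with label $\kappa$ is labeled by the first applicable rule.
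\begin{enumerate}
\item A child touching a solid cube of $\cQ_j$ gets the color of that cube.
\item If the neighbor of $Q$ across a face has a longer label, then the window of this face gets that label. We call this window a \emph{plate}, also when the neighbor is solid.
\item The hub $i$ gets the label $\kappa i$. So does each of its arms that points to a neighbor whose label is comparable with $\kappa i$.
\item An initial lexicographic segment of $\{5,\dots,4+b/4\}^n$ gets one fixed color. Its length is chosen so that $Q$ has exactly $(b/4)^n$ solid children.
\item The remaining children are blank.
\end{enumerate}

Solid cubes of different colors are at least one cube apart. So (1) is unambiguous, and the layers it creates for different colors do not touch. Rule (4) can be met for large $c_0$, because (1)--(3) label at most $C(n)b^n/c_0$ children. Non-blank children with different labels touch only where an arm meets a plate, and there the labels are comparable. Thus the rules can be iterated. Each non-solid cube has exactly $M=b^n-(b/4)^n$ non-solid children.

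Start with a blank grid $\cQ_{j_0}$ and let $j_0\to-\infty$. A diagonal argument labels all grids in accordance with the rules. The cubes containing the origin are blank, and they exhaust $\R^n$. We let $\cC_v$ be the family of non-solid cubes in $\cQ_{j(v)-2}$. Then (a) holds.

We record one connectivity property.
\begin{itemize}
\item[(C)] Let $Q$ be non-solid, and fix a set of words containing the empty word. Then the children of $Q$ with labels in this set are face-connected. So are the grandchildren with labels in this set.
\end{itemize}
Indeed, the blank children are what remains after removing some boundary layers, the separated crosses and the segment in (4). They are face-connected, and every other child is joined to them through children with its own label. For grandchildren, note that two non-solid cubes with a common face have adjacent blank children, and that by (1) a solid cube continues with its own color into each non-solid neighbor.

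\subsection*{Marks}
Fix $j\le0$. We \emph{$j$-mark} all cubes of $\cQ_j$. Recursively, in a non-solid $j$-marked cube we mark the hubs, and also the labeled arms and the plates that belong to faces shared with $j$-marked cubes of the same size.

The label of a marked child strictly extends that of its parent, so marking stops by the grid $\cQ_{j+p}$. By induction, a $(j-1)$-marked cube in $\cQ_j$ or a later grid is $j$-marked. Marked descendants of a cube reach its boundary only in the windows of faces shared with marked cubes. This implies:
\begin{itemize}
\item[(M)] If a $j$-marked cube $R'$ meets a larger $j$-marked cube $R$, then the label of $R'$ extends that of $R$.
\end{itemize}
To see this, consider the ancestor of $R'$ in the grid of $R$. It equals $R$ or shares a face with it, and their labels are comparable. If the ancestor has the shorter label, then $R'$ lies in its plate on that face.

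For a word $\pi$, let $F_\pi$ be the union of the $0$-marked cubes whose labels extend $\pi$. For $j<0$, let $F_{(k,j)}$ be the union of the cubes of color $k$ in $\cQ_j$ and the following graph. Whenever two $j$-marked cubes of color $k$ share a $d$-dimensional piece of boundary, join their centers to the center of that piece.

We have $F_\emptyset=\R^n$. By (1) and the comparison of marks above, $F_{v'}\subset F_v$ for each successor $v'$ of $v$. By (M), the sets belonging to different successors are disjoint. We denote their union by $F_v'$.

A \emph{cell} is a maximal cube among those that are solid, or that lie in a grid of positive index and are not $0$-marked. The cells tile $\R^n$. Touching cells belong to equal or consecutive grids. This follows from (1) if the larger cell is solid. Otherwise the larger cell is unmarked, and no smaller marked cube touches it.

\begin{lemma}\label{conn}
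Let $Q\in\cC_v$. Then $F_v\cap Q$ and $Q\setminus F_v'$ are non-empty and connected, and $F_{v'}$ meets $\inte Q$ for each successor $v'$. The number of cells in $Q$ that meet $F_v$ and do not lie in $F'_v$ is $\lesssim(C_0\nu)^p$.
\end{lemma}

\begin{proof}
Put $j=j(v)$. Let $\pi=v$ if $v$ is a word, and $\pi=k$ if $v=(k,j)$. Call a $j$-marked cube \emph{relevant} if its label is comparable with $\pi$, and \emph{ripe} if its label extends $\pi$.

\emph{Connectivity of $F_v\cap Q$.} Start with the relevant grandchildren of $Q$, which are face-connected by (C). Replace each unripe member by its relevant marked children. These form one hub with some of its arms, together with plates at the ends of some of these arms, and so they are face-connected. Adjacency between members is also preserved. If two unripe members have equal labels, their arms meet. If the labels differ, the plate in the member with the shorter label meets the other member when that is ripe, and its relevant arm when it is not. After at most $p$ steps we obtain a face-connected family $\mathcal F$, consisting of the maximal ripe cubes in $Q$.

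A ripe cube $R'$ outside $Q$ may also touch $Q$. We check that $R'\cap Q$ then meets a ripe cube in $Q$. There are three cases.
\begin{itemize}
\item If $R'$ shares a face with a marked cube of its own size in $Q$, then that cube is ripe or has a ripe plate on this face. This case covers the ends of marked arms.
\item If $R'$ belongs to a marked plate, then the cube across the plate has the same label.
\item Otherwise $R'\in\cQ_j$ touches $Q$ in dimension less than $d$. It then lies in or touches a solid cube of $\cQ_{j-1}$. So does its mirror image in $Q$, which therefore has the same color.
\end{itemize}
It follows that $F_v\cap Q$ is connected. This includes the case $j<0$, since the graph in $F_v$ records all face contacts between ripe cubes.

\emph{The complement.} Following hubs from a blank child or grandchild of $Q$ shows that each $F_{v'}$ meets $\inte Q$. If $v=(k,j)$ with $j\le0$, then $F'_v\cap Q$ consists of the children of color $k$, a graph, and a part of $\partial Q$. Its complement is connected by (C), since $n\ge3$.

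If $v=\pi$ is not a color, start with the grandchildren whose labels do not strictly extend $\pi$. They are face-connected by (C). Repeatedly subdivide the non-solid marked members, discarding the marked children whose labels strictly extend $\pi$. Only hubs, arms and plates are discarded. What remains of a subdivided cube is face-connected and includes all its boundary children outside the windows. So the family stays face-connected. In the end its union is the closure of $Q\setminus F_v'$, and this proves that $Q\setminus F_v'$ is connected.

\emph{Counting.} Let $a_i$ be the number of cubes created at step $i$ in the construction of $\mathcal F$. Let $e_i$ be the number of pairs of face-adjacent relevant cubes in $\cQ_{j+i}$ that have different labels, are not both ripe, and have at least one member in $Q$. For $i>0$, such a pair consists of the end of an arm and a cube of a plate. Each pair gives rise to one plate and to at most two pairs at the next step, one on either side of the plate. Thus
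\[
e_{i+1}\le2e_i,\qquad a_{i+1}\le C_0\nu\,a_i+b^ne_i,\qquad a_0,e_0\lesssim1.
\]
Hence $\#\mathcal F\lesssim(C_0\nu)^p$. The same bound holds for the number of maximal ripe cubes in each neighbor of $Q$.

It remains to see that each cell to be counted meets a maximal ripe cube whose side is at most $b$ times its own. If $\pi$ is a color, this follows from (1). Otherwise, suppose that the cell meets a still larger ripe cube. Its parent is marked, and is ripe by (M). The label of the parent is exactly $\pi$, because the cell does not lie in $F_v'$. So the parent is itself a maximal ripe cube.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{wada}]
Triangulate the tiling by cells, using finitely many simplex shapes, so that all cells and all sets $F_v$ are subcomplexes. Then subdivide barycentrically. Now these subcomplexes are full, and no edge joins two disjoint sets $F_v$.

A cell in $\cQ_i$ misses $F_{(k,j)}$ if $j<i-p-1$, and if $i<0$ it lies in some $F_{(k,i)}$. So for each vertex $x$ of the triangulation there is a last $v$ with $x\in F_v$. Put $u(x)=v$. The values on one simplex lie on a path from the root, within distance $\lesssim p$ of each other. Extend $u$ linearly along this path.

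A point outside the cubes of $\cC_v$ lies in some $F_{(k,j(v)-2)}$, and so it is not in $U_v$. For $Q\in\cC_v$, let $V_1$ be the set of $x\in Q$ with $u(x)$ at distance less than $2/3$ from the subtree rooted at $v$. Let $V_2$ be the set of $x\in Q$ with $u(x)$ at distance less than $2/3$ from $v$, or outside this subtree. Linear deformation in each simplex shows that $V_1$ has the homotopy type of $F_v\cap Q$, and $V_2$ that of $Q\setminus F_v'$. So $V_1$ and $V_2$ are connected open subsets of $Q$ that cover it. By the Mayer--Vietoris sequence, $V_1\cap V_2=R(v,Q)$ is connected. The statement about midpoints follows from Lemma~\ref{conn} and continuity. This proves (b).

By Lemma~\ref{conn}, $R(v,Q)$ meets $\lesssim(C_0\nu)^p$ simplices. A standard edgewise subdivision of each simplex into $\lesssim p^n$ simplices of bounded eccentricity gives (c).
\end{proof}

\section{Proof of the lower bound}\label{s:proof}

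Using Proposition~\ref{wada}, we construct a map that omits $q=\nu^{dp}$ points and has $K_O\lesssim\Lambda$. Uniformity always refers to all $p$ at once. On each simplex, the simplicial metric is comparable to a multiple of the Euclidean one. We may therefore estimate distortion in the simplicial metric.

\subsection*{Gates}
A \emph{gate} is a pair $g=(e,Q)$, where $e$ is an edge from $v$ to a successor $v'$, and $Q\in\cC_v$. Let $Q'\in\cC_{v'}$ contain $Q$. We say that $g$ \emph{joins} $(v,Q)$ to $(v',Q')$, and put
\[
R_g=R(v,Q)\cap R(v',Q').
\]
Choose $x_g\in\inte Q$ such that $u(x_g)$ is the midpoint of $e$. Refine the triangulation toward each $x_g$ in Whitney fashion, through $\Lambda$ dyadic scales, keeping the eccentricities bounded. Each $R(v,Q)$ comes near only boundedly many of the points $x_g$. Afterwards, the number of $n$-simplices that meet any $R_g$, or any $R(v,Q)$, is comparable to $\Lambda$.

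\subsection*{Slabs}
For $e=vv'$ as above, let $K_e$ be the union of
\begin{itemize}
\item the $n$-simplices that miss $U_v$ and are mapped into the component of $T\setminus\{v\}$ containing $v'$, and
\item the $1$-skeleta of the $n$-simplices that meet $U_{v'}$.
\end{itemize}
Let $\Sigma_e$ be the boundary of the second derived neighborhood of $K_e$. The map $u$ sends $\Sigma_e$ close to the middle third of $e$. So the hypersurfaces $\Sigma_e$ are disjoint, and they cut $\R^n$ into uniform \emph{slabs} $W_v$, adjacent according to $T$.

If an $n$-simplex $\sigma$ meets $U_v$, then $W_v\cap\sigma$ is connected. Indeed, it is either a derived neighborhood of a subcomplex containing the $1$-skeleton of $\sigma$, or the complement of a derived neighborhood of a subcomplex of $\partial\sigma$. Moreover, $W_v$ meets every $d$-face that meets $U_v$; here we use $d\ge2$. Hence a walk through such faces can be followed in $W_v$ with steps of bounded length. Every point of $W_v$ is at bounded distance, within $W_v$, from one of these sets $W_v\cap\sigma$.

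The hypersurface $\Sigma_e$ meets each $n$-simplex that meets $U_v\cap U_{v'}$. Conversely, each point of $\Sigma_e$ lies in such a simplex or in the derived neighborhood of its $1$-skeleton. So, for some gate $g$ on $e$, the point is at bounded distance within both adjacent slabs from a simplex meeting $R_g$.

Since $R(v,Q)$ is connected, a spanning tree gives a closed walk in $W_v$ that visits every $n$-simplex meeting $R(v,Q)$, each boundedly often. We call it the \emph{tour} of $(v,Q)$. By inserting evenly spaced pauses, we give all tours the same number $r$ of steps, with $r$ comparable to $\Lambda$. Boundedly many tours pass through any simplex.

\subsection*{Boundary maps}
Orient each $\Sigma_e$ as a boundary of the slab nearer to the root. Let $\beta_e\colon\Sigma_e\to S$ be a uniform positive Alexander map \cite{Al}. It sends the simplices of a barycentric subdivision alternately onto the two cubes of $S$. Fix a generic point $y\in\inte D$, and allot each point of $\beta_e^{-1}(y)$ to a nearby gate on $e$, in the sense just described.

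Each gate $g$ receives $\lesssim\Lambda$ points, and $R_g$ meets $\gtrsim\Lambda$ simplices. By adding boundedly many sheets in each of these simplices, we arrange that every gate has the same number $z_0+1\lesssim\Lambda$ of points. For each gate we add one of the sheets along a slit over $O$. This sheet contains a disk $D_g$ that $\beta_e$ maps homeomorphically onto $D$. One of the points of $g$ lies in $D_g$.

On each of the two tours joined by $g$, attach the other $z_0$ points to nearby steps. At most a bounded number $h_0$ of them are attached to any step. Let $L$ be a power of two with
\[
(h_0+1)r\le L<2(h_0+1)r,
\]
and put $m=L^{1/d}$. Write $z_0+L=h_1+\dots+h_r$, with integers $h_i$ as equal as possible. Then $h_0<h_i\lesssim1$ for $i\ge1$, and $L\lesssim\Lambda$.

\subsection*{Connectors}
Take a two-sided collar $\Sigma_e\times[-1,1]$. From each disk $D_g\times\{\pm1\}$, push a thin finger into the adjacent slab, once around the corresponding tour. This turns $D_g\times[0,1]$ and $D_g\times[-1,0]$ into copies of $Y_L$. The top $D_L$ of each copy has $L$ unit sections, each containing one point of $\Pi^{-1}(y)$. At step $i$ of the tour we leave as many sections as are needed to bring the number of points of $g$ at that step to $h_i$.

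Only boundedly many sections lie in any simplex. Since $n\ge3$, the fingers can be taken to be regular neighborhoods of disjoint arcs. By the locality principle they are uniformly embedded. Removing them keeps bounded distances in the slabs bounded.

Now add a further collar on either side. We obtain the \emph{connector} of $e$. It is $\Sigma_e\times[-2,2]$, with each $D_g\times[-2,2]$ replaced by two copies of $X_L$ joined along their bottoms. Map it to $S\times[-2m,2m]$, using the map $w$ of Lemma~\ref{finger} and its mirror image on these copies, and $(x,t)\mapsto(\beta_e(x),mt)$ elsewhere. The resulting map has distortion $\lesssim m^{n-1}=L$.

From now on, $W_v$ denotes what is left of the slab. The connector of an edge $e$ at $v$ induces a uniform boundary map $\beta_{v,e}$ on $W_v$. Let $Z_v$ be the family with $h_i$ points at step $i$ of each tour in $W_v$. Every point of $W_v$ is at bounded distance from $Z_v$. By Proposition~\ref{wada}(a), each $(v,Q)$ has one gate on $e$, unless $e$ lies on a ray and leads to $v$ from its predecessor; then it has $M$ gates on $e$. Accordingly,
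\[
\beta_{v,e}^{-1}(y)\sim Z_v\qquad\text{or}\qquad\beta_{v,e}^{-1}(y)\sim MZ_v .
\]

\subsection*{Filling the slabs}
The boundary maps of $W_v$ are thus balanced, unless $v=(k,-i)$ with $i\ge1$. For such $v$, let $a_i\colon S\to S$ be induced by multiplying $x_l$ by $M$, where $l\equiv i\pmod d$. Replace the boundary map $\beta$ toward the successor by $a_i\circ\beta$. Lifting arcs from $y$ to the $M$ points of $a_i^{-1}(y)$ shows that $(a_i\circ\beta)^{-1}(y)\sim MZ_v$.

Let $N_v$ be a sphere with one hole for each edge at $v$. For the vertices $(k,j)$ we take $N_v=S\times[0,1]$. Proposition~\ref{ext} now gives a single map $\alpha$ and uniform positive maps $W_v\to N_v$, whose boundary values are the given ones followed by $\alpha$. We follow the maps on the connectors by $\alpha\times\id$ as well.

The map $a_i$ is a chain of $M$ copies of $S$, glued crosswise along the faces $\{x_l=1\}$ and $\{x_l=0\}$ in turn. Hence both $\alpha\circ a_i$ and $a_i\circ\alpha$ arise from $a_i$ by adding $sM$ sheets. By Corollary~\ref{conc}, they are joined by a positive map of $S\times[0,1]$; only $d$ such maps are needed. We compose this map with $\beta\times\id$ and insert it in a collar of the slab. The map on $W_{(k,-i)}$ is still uniform, and its boundary value toward the successor is now $a_i\circ\alpha\circ\beta$.

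Put $\Phi_0=\id$ and $\Phi_i=a_1\circ\dots\circ a_i$. All singular values of $D\Phi_i$ are comparable to $M^{i/d}$, and so
\[
\Psi_i(x,t)=(\Phi_i(x),M^{i/d}t)
\]
has bounded distortion. For $i\ge1$, follow the maps on $W_{(k,-i)}$ and on the connector that precedes it by $\Psi_{i-1}$. Since $\Phi_{i-1}\circ a_i=\Phi_i$, the maps to $S$ now agree on both sides of every interface.

\subsection*{The target}
Identify $S$ with the boundary of a cube centered at the origin of $\R^n$. The map $(x,t)\mapsto e^{-t}x$ sends cylinders of any length onto cubical shells with bounded distortion. Realize $N_\emptyset$ as $\sn$ with $\nu^d$ cubes removed. For the other words that are not colors, realize $N_v$ as a fixed cube with $\nu^d$ smaller cubes removed.

Using similarities, nest these pieces and shells as prescribed by $T$. Along the ray of a color $k$, the cylinders have infinite total length, so the shells shrink to a point $y_k$. The $q$ points $y_k$ are distinct and lie in none of the pieces.

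The slabs and connectors form a locally finite cover of $\R^n$. Their maps therefore combine to a non-constant, locally Lipschitz map
\[
f\colon\R^n\to\sn\setminus\{y_k:k\text{ a color}\},\qquad K_O(f)\lesssim L\lesssim\Lambda .
\]

\begin{proof}[Proof of Theorem~\ref{main}]
The upper bound follows from Theorem~\ref{upper} and $K_I\le K_O^{n-1}$. For the lower bound we may assume $\eps<1$. Since $p^n\lesssim2^p$, the construction shows that
\[
q_0\bigl(n,\,C(n,\nu)(2C_0\nu)^p\bigr)\ge\nu^{(n-1)p}\qquad\text{for all }p\ge1.
\]
As $C_0$ depends only on $n$, we can fix $\nu$ so large that $(2C_0\nu)^{n-1-\eps}\le\nu^{n-1}$. The function $K\mapsto q_0(n,K)$ is non-decreasing and at least $1$. Hence $q_0(n,K)\ge c(n,\eps)K^{n-1-\eps}$ for all $K\ge1$.
\end{proof}

\end{document}
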